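\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\newcommand{\qed}{\unskip\nobreak\hfill\mbox{ $\Box$}\par\medskip}
\def\bbbc{{\mathbb C}}
\def\bbbq{{\mathbb Q}}
\def\bbbz{{\mathbb Z}}
\def\cL{{\cal L}}
\def\Res{\mathop{\rm Res}\nolimits}
\def\Log{\mathop{\rm Log}\nolimits}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}

\begin{document}

\title{Linear independence of some $p$-adic $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $1$, the $2$-adic Catalan constant $\zeta_2(2)$ and the
$2$-adic zeta-value $\zeta_2(3)$ are linearly independent over $\bbbq$.
We also prove the $p$-adic analogue of the strong Chowla--Milnor conjecture
in weight $2$ for the moduli $5,8$ and in weight $3$ for the moduli $5,7,8$.
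For every prime power modulus we show that any two essentially different
$p$-adic Hurwitz zeta-values of weight $3$ are, together with $1$, linearly
independent. The proofs use multipoint Pad\'e approximations to $p$-adic
polygamma functions.
\end{abstract}

\section{Introduction}
Let $\chi$ be an even Dirichlet character and $k\ge2$ an integer. The value
$L_p(k,\chi)$ of the Kubota--Leopoldt $L$-function is expected to be
transcendental, but even its irrationality is rarely known. Write
$\zeta_2(s)=L_2(s,1)$. Calegari \cite{Cal05} proved that $\zeta_2(2)$,
$\zeta_2(3)$ and $L_3(3,1)$ are irrational. The first of these numbers is the
$2$-adic counterpart of Catalan's constant. The irrationality of $\zeta_2(5)$
was shown by Calegari, Dimitrov and Tang \cite{CDT26} and by Lai, Sprang and
Zudilin \cite{LSZ25}, and that of $\zeta_2(7)$ very recently by Kilani
\cite{Kil26}.

All these numbers are combinations of values of the $p$-adic Hurwitz
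zeta-function, which we normalise as
\begin{equation}\label{defZ}
Z_k(x)=\frac1{k-1}\sum_{i\ge0}\binom{1-k}{i}B_i\,x^{1-k-i},\qquad |x|_p>1.
\end{equation}
Here the $B_i$ are the Bernoulli numbers, with $B_1=-1/2$. Beukers
\cite{Beu08} proved that $Z_2(a/q)$ and $Z_3(a/q)$ are irrational whenever
$q\ge3$ is a power of $p$ and $p\nmid a$.

Less is known about linear independence. Sprang \cite{Spr20} obtained
asymptotic lower bounds for the dimension of the span of $p$-adic $L$-values,
but these do not identify which values are independent. Explicit sets of
independent Hurwitz values were found by Bel \cite{Bel07}, by Hirose, Kawashima
and Sato \cite{HKS17} and by Kawashima and Po\"els \cite{KP25,KP26}. Their
results need $|x|_p$ to be large. For instance, $1,Z_2(1/p),Z_3(1/p)$ are
known to be linearly independent when $p\ge144$, see \cite[Table 1]{KP26}.
For $L$-values one needs the smallest denominators instead: $\zeta_2(k)$ is a
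rational multiple of $Z_k(1/4)$.

In Theorem \ref{mainI} we show that
$$1,\qquad \zeta_2(2),\qquad \zeta_2(3)$$
are linearly independent over $\bbbq$. The same holds for
$1,L_2(2,\chi_8),L_2(3,\chi_8)$, where $\chi_d$ denotes the even quadratic
character of conductor $d$.

Our other results concern values of a single weight. The Chowla--Milnor
conjecture \cite{Mil83} says that the real Hurwitz values $\zeta(k,a/q)$, with
$0<a<q$ and $a$ prime to $q$, are linearly independent over $\bbbq$. The
strong form, due to Gun, Murty and Rath \cite{GMR11}, adds the number $1$ to
the list. The case $(k,q)=(2,3)$ was settled in \cite{CDT24}, and \cite{LaiLi25}
gives dimension bounds for large $q$. In the $p$-adic setting we have
$Z_k(1-x)=\pm Z_k(x)$, so the natural analogue of the strong form reads as
follows.
\begin{quote}
${\rm CM}(k,q)$: \emph{The numbers $1$ and $Z_k(a/q)$, with $0<a<q/2$ and
$p\nmid a$, are linearly independent over $\bbbq$.}
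\end{quote}
Here $q$ is a power of $p$. For $q=3,4$ this is an irrationality statement,
covered by \cite{Beu08} when $k=2,3$. The first moduli with more than one
Hurwitz value are $5,7,8$. In Theorem \ref{mainIII} we prove ${\rm CM}(k,q)$ for
$$(k,q)=(2,5),\ (2,8),\ (3,5),\ (3,7),\ (3,8).$$
The general case remains open. However, Theorem \ref{mainII} shows for
\emph{every} prime power $q$ that $1,Z_3(a/q),Z_3(b/q)$ are linearly
independent unless $a\equiv\pm b\pmod q$.

Here is the idea. From a linear relation we build an odd or even combination
$f$ of polygamma functions in which the relation occurs as a Taylor
coefficient at $0$. By parity the neighbouring coefficients vanish. So one
relation makes three or four consecutive Taylor coefficients rational, at $0$
and hence at every integer. The determinant of the corresponding rational
interpolation problem then violates the product formula. We impose no
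conditions at infinity, and all constants come out in closed form.

The method owes much to earlier work. Pad\'e approximations to the series
(\ref{defZ}) were used for irrationality proofs by Pr\'evost \cite{Pre96}, and
$p$-adically by Beukers \cite{Beu08}. Our use of parity is a local version of
the well-poised symmetry of Ball and Rivoal \cite{BalRiv01}. Hankel
determinants of linear forms appear in Zudilin's paper \cite{Zud17}. That their
denominators are much smaller than the entries suggest is the key point of
Fauzan's proof of the irrationality of $\zeta(5)$ \cite{Fau26}, and of
\cite{Kil26}. The closest work to ours is Lai's proof \cite{Lai26} of the linear
independence of the real numbers $1,\zeta(3),\zeta(4)$; see also \cite{Tan26} for
$1,\zeta(2),\zeta(3)$. As in \cite{Lai26}, we attach a determinant with multiple
poles to a hypothetical relation, and we bound its denominator by sorting the poles
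into residue classes and using rank restrictions. For non-vanishing we use the
difference equation of $f$. A shift relation serves the same purpose in
Davidson's paper \cite{Dav26}.

The Appendix recalls how $L$-values are expressed in terms of the $Z_k$.

\section{Arithmetic considerations}\label{arith}
Throughout, $q\ge3$ is a power of the prime $p$, the letter $\ell$ denotes a
prime different from $p$, and $\gamma$ is Euler's constant. We put
$x_+=\max(x,0)$ and
$$L=\log q+\frac{\log p}{p-1}.$$
Our contradictions will come from the product formula
\begin{equation}\label{product}
\log|A|+\log|A|_p+\sum_{\ell}\log|A|_\ell=0,\qquad A\in\bbbq^*.
\end{equation}

Fix integers $e\ge1$, $M\ge2$ and a real number $0\le y<1/2$. Put
$\eta=M/2-y$, and
$$\kappa=y(1/2-y)+y^2\log(2y)\quad\mbox{if $M$ is even and $y>0$},\qquad
\kappa=0\quad\mbox{otherwise}.$$
Let $n$ be an odd integer which tends to infinity, and put
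$$J=\{j\in\bbbz: |j|<n/2\},\qquad D(z)=\prod_{j\in J}(z-j)^M,\qquad N=Mn.$$
So $J$ has $n$ elements and $D$ has degree $N$. In this section $m$ is any
integer with
\begin{equation}\label{sizem}
m\le N/2,\qquad m=\eta n+O(1).
\end{equation}
In particular $m(N-m)=(M^2/4-y^2)n^2+O(n)$. Implied constants may depend on
everything except $n$.

We use the prime number theorem in two forms. If $\phi$ is continuous with
compact support in $[0,\infty)$ and $p\nmid u$, then
\begin{equation}\label{pnt}
\sum_{\ell\equiv u\ ({\rm mod}\ q)}\phi(\ell/n)\log\ell
=\frac{n}{\varphi(q)}\int_0^\infty\phi(x)\,dx+o(n).
\end{equation}
Moreover, with summation over all $\ell\ne p$ and $i\ge1$,
\begin{equation}\label{mertens}
\sum_{\ell^i\le X}\frac{\log\ell}{\ell^i}
=\log X-\gamma-\frac{\log p}{p-1}+o(1).
\end{equation}

For a residue class $c$ modulo $d$, let $\nu_c$ be the number of elements of
$J$ in $c$. Define
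$$\beta(d)=\max\sum_{c\bmod d}m_c(e+M\nu_c-m_c),$$
where the maximum is over all integers $m_c\ge0$ with sum $m$.

\begin{lemma}\label{smallprimes}
We have
\begin{eqnarray*}
\sum_{\ell\le n/2}\ \sum_{\ell^i\le qn}\beta(\ell^i)\log\ell
&\le& m(N-m)\Bigl(\log n-\frac{\log p}{p-1}\Bigr)\\
&&+\ n^2\Bigl(\frac{e\eta}2-\frac{5M^2}{16}+y^2(\gamma+\log2)-\kappa+o(1)\Bigr).
\end{eqnarray*}
\end{lemma}

{\bf Proof}. The terms with $\ell^i>n/2$ have $i\ge2$. There are $O(\sqrt n)$
of them, and for each we have $\nu_c\le2$, so $\beta(\ell^i)\le(e+2M)m$.
They contribute at most $o(n^2)$.

Now let $d\le n/2$. Put $x_c=M\nu_c/2-m_c$ and $Y=N/2-m=yn+O(1)$. Then
$$\sum_c m_c(e+M\nu_c-m_c)=em+\frac{M^2}4\sum_c\nu_c^2-\sum_cx_c^2,
\qquad \sum_cx_c=Y.$$
Since $J$ consists of consecutive integers,
$\sum\nu_c^2=n^2/d+d\{n/d\}(1-\{n/d\})$. By Cauchy's inequality
$\sum x_c^2\ge Y^2/d$. When $M$ is even the $x_c$ are integers, so that also
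$\sum x_c^2\ge Y$. Hence
$$\beta(d)\le em+\frac{m(N-m)}d+\frac{M^2}4\,d\{n/d\}(1-\{n/d\})-K(d),$$
where $K(d)=(Y-Y^2/d)_+$ for even $M$ and $K(d)=0$ for odd $M$.

We multiply by $\log\ell$ and sum over $d=\ell^i\le n/2$. For the second term we
use (\ref{mertens}). For the other three we use (\ref{pnt}), since proper prime
powers are negligible there. Up to $o(n^2)$, the first term gives $e\eta n^2/2$.
The last gives $-\kappa n^2$, because
$\int_y^{1/2}(y-y^2/x)\,dx=y(1/2-y)+y^2\log(2y)$ for $y>0$. The third gives
$M^2n^2/4$ times
$$\int_2^\infty\frac{\{u\}(1-\{u\})}{u^3}\,du
=\sum_{i\ge2}\Bigl(\frac1{2i}+\frac1{2i+2}-\log\frac{i+1}i\Bigr)
=\gamma+\log2-\frac54 .$$
Adding the four contributions proves the Lemma.
\qed

The archimedean counterpart of this estimate concerns the polynomial
$$V=\prod_{1\le a<b\le m}(z_b-z_a).$$

\begin{lemma}\label{energy}
Uniformly for complex numbers $z_1,\ldots,z_m$ at distance $1/(2q)$ from $J$,
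$$\log\left|\frac{V^2}{D(z_1)\cdots D(z_m)}\right|
\le-m(N-m)\log n+n^2\Bigl(\frac{3M^2}8-y^2\log4+o(1)\Bigr).$$
\end{lemma}

{\bf Proof}. Let $\lambda$ be Lebesgue measure on $[-1/2,1/2]$. Write
$I(\mu,\mu')=\iint\log|x-x'|\,d\mu(x)d\mu'(x')$ and $I(\mu)=I(\mu,\mu)$. Then
$I(\lambda)=-3/2$, and $U(x)=\int\log|x-t|\,d\lambda(t)$ is continuous on
$\bbbc$.

Put $x_a=z_a/n$. The function $t\mapsto\log|z_a-t|$ is monotone on either side of
${\rm Re}\,z_a$. Comparing a sum with an integral we get
$\log|D(z_a)|=N\log n+NU(x_a)+O(\log n)$. So the left hand side of the Lemma
equals
$$-m(N-m)\log n+\Phi_n+O(n\log n),\qquad
\Phi_n=\sum_{a\ne b}\log|x_a-x_b|-N\sum_aU(x_a).$$
Take any sequence of configurations with $n\to\infty$. After passing to a
subsequence, the measures $n^{-1}\sum_a\delta_{x_a}$ converge weakly to a
measure $\mu$ of mass $\eta$ on $[-1/2,1/2]$. Replace the logarithm in the first
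sum by $\max(\log,-R)$, pass to the limit, and let $R\to\infty$. This gives
$$\limsup n^{-2}\Phi_n\le I(\mu)-MI(\mu,\lambda).$$
We may assume that $I(\mu)$ is finite. The right hand side is then
$I(\mu-M\lambda/2)+3M^2/8$.

Let $\alpha$ be the arcsine probability measure on $[-1/2,1/2]$. Its logarithmic
potential $\int\log|x-t|\,d\alpha(t)$ equals $-\log4$ on this interval. The signed
measure $\mu_0=\mu-M\lambda/2+y\alpha$ has mass zero, so $I(\mu_0,\alpha)=0$.
A compactly supported signed measure of mass zero, whose positive and negative
parts have finite energy, satisfies $I(\mu_0)\le0$ \cite[Lemma I.1.8]{SafTot97}.
Therefore
$$I(\mu-M\lambda/2)=I(\mu_0)+y^2I(\alpha)\le-y^2\log4,$$
as required.
\qed

\section{Difference equations}\label{difference}
Let $S$ be a set of integers $0<a<q$ prime to $p$, stable under $a\mapsto q-a$.
We also regard $S$ as a set of residue classes modulo $q$. We say that a power
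series $f\in\bbbq_p[[z]]$ has \emph{type $(S,e)$} if it converges for $|z|_p<q$
and satisfies
\begin{equation}\label{diffeq}
f(z+1)=\sigma f(z)+r(z),\qquad
r(z)=\sum_{a\in S}\sum_{i=1}^e\frac{c_{a,i}}{(z+a/q)^i}.
\end{equation}
Here $\sigma=\pm1$ and the $c_{a,i}$ are rational numbers, not all zero.

When $p=2$, some of our functions extend to a larger domain. We put $\delta=1$
if $p=2$ and $f$ is the restriction of a power series in $1/(z-1/q)$ which
converges for $|z-1/q|_2>q/2$. In any case we are allowed to put $\delta=0$.

\begin{lemma}\label{notrational}
No rational function $g$ satisfies $g(z+1)=\sigma g(z)+r(z)$.
\end{lemma}

{\bf Proof}. Such a $g$ has a pole in a class modulo $\bbbz$ which contains a
pole of $r$. Let $u\le u'$ be the smallest and largest poles of $g$ in that
class. Then $g(z+1)-\sigma g(z)$ has poles at both $u-1$ and $u'$. But $r$ has at
most one pole in each class.
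\qed

Let $T$ be the Taylor polynomial of $f$ of degree $<M$ at $0$.

\begin{lemma}\label{expansion}
For every integer $j$ we have $f(z)=F_j(z)+O((z-j)^M)$, where
$$F_j(z)=\sigma^jT(z-j)+\sum_\tau r_\tau(z).$$
Here $\tau$ runs over the elements of $\frac1q\bbbz$ strictly between $0$ and $j$
with $q\tau\bmod q\in S$, and $r_\tau(z)=\pm\sum_{i=1}^ec_{a,i}(z-\tau)^{-i}$ for
some $a\in S$.
\end{lemma}

{\bf Proof}. Iterating (\ref{diffeq}) we find that $f(z)-\sigma^jf(z-j)$ equals
$\sum_{i=1}^j\sigma^{i-1}r(z-i)$ when $j\ge0$, and
$-\sum_{i=0}^{|j|-1}\sigma^{i+1}r(z+i)$ when $j<0$.
\qed

\section{Some $p$-adic identities}
Let $\Log$ be the $p$-adic logarithm with $\Log p=0$. We complete
(\ref{defZ}) by
$$Z_1(x)=-\Log x+\sum_{i\ge1}\frac{(-1)^iB_i}{i}\,x^{-i},$$
which is minus Diamond's digamma function \cite{Dia77}. Since $|B_i|_p\le p$,
all these series converge for $x\in\bbbc_p$ with $|x|_p>1$. The next Lemma is
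well known, see \cite{Dia77} and \cite[Section 4]{Beu08}.

\begin{lemma}\label{identities}
For all $k\ge1$ we have
\begin{enumerate}
\item $Z_k'(x)=-kZ_{k+1}(x)$,
\item $Z_k(x)-Z_k(x+1)=x^{-k}$,
\item $Z_k(1-x)=(-1)^{k-1}Z_k(x)$.
\end{enumerate}
\end{lemma}

{\bf Proof}. The first identity follows by termwise differentiation. It reduces
the other two to the case $k=1$. The coefficient of $x^{-t}$ in
$Z_1(x+1)-Z_1(x)$ is
$$\frac{(-1)^t}t\sum_{i=0}^{t-1}\binom tiB_i,$$
which is $-1$ for $t=1$ and $0$ for $t>1$. This proves the second identity. As
$B_i=0$ for odd $i>1$, we have $Z_1(-x)=Z_1(x)-1/x$. Together with the second
identity at $-x$ this gives the third.
\qed

\begin{lemma}\label{analytic}
Let $a$ be an integer prime to $p$. Let $g(z)$ be $Z_k(z+a/q)$ or, in case
$p=2$, possibly $Z_k((z+a/q)/2)$.
\begin{enumerate}
\item On $|z|_p<q$ the function $g$ is a convergent power series in $z$ with
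coefficients in $\bbbq_p$.
\item Let $p=2$ and $w=z-1/q$. On $|w|_2>q/2$ the function $g$ (if $k\ge2$) or
$g+\Log w$ (if $k=1$) is a convergent power series in $1/w$.
\end{enumerate}
\end{lemma}

{\bf Proof}. In the first case write $z+a/q=(a/q)(1+t)$ with $t=qz/a$. In the
second write $z+a/q=w(1+t)$ with $t=(a+1)/(qw)$, and note that $a+1$ is even.
In both cases $|t|_p<1$ and $|z+a/q|_p>1$. Now expand the logarithm and the
negative powers of $1+t$ in the definition of $Z_k$.
\qed

\section{Pad\'e approximations}\label{pade}
In this section and the next, $f$ has type $(S,e)$ and we assume that
\begin{equation}\label{hypothesis}
f(0),\ f'(0),\ \ldots,\ f^{(M-1)}(0)\in\bbbq.
\end{equation}
After multiplying $f$ by a positive integer we may suppose that the $c_{a,i}$
and the coefficients of $T$ are integers. For a polynomial $P$ define
$$\cL_j(P)=\Res_{z=j}\frac{Pf}{D}=\Res_{z=j}\frac{PF_j}{D},\qquad
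\cL=\sum_{j\in J}\cL_j.$$
The Hankel determinants
$$\Delta_m=\det\bigl(\cL(z^{a+b})\bigr)_{0\le a,b<m},\qquad \Delta_0=1,$$
are rational numbers. They govern the interpolation of $f$, to order $M$ at the
points of $J$, by rational functions.

\begin{proposition}\label{nonvanishing}
Let $h=\lfloor\eta n\rfloor$. There is an $m$ with $h-M-eq\le m\le h$ and
$\Delta_m\ne0$.
\end{proposition}

{\bf Proof}. Let $m\le h$ be maximal with $\Delta_m\ne0$. There is a monic
$Q\in\bbbq[z]$ of degree $m$ with $\cL(z^iQ)=0$ for $0\le i<m$. We claim that
this holds for all $i<h$. If not, let $m+t<h$ be the first index for which
$c=\cL(z^{m+t}Q)\ne0$. Consider the matrix of the bilinear form $\cL(P_1P_2)$ in
the basis
$$1,\ldots,z^{m-1},\ Q,\ zQ,\ \ldots,\ z^tQ.$$
It is block diagonal. Its second block has entries $c$ on the antidiagonal and
zeros above it. Hence $\Delta_{m+t+1}=\pm c^{t+1}\Delta_m\ne0$, contrary to the
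choice of $m$.

Let $P$ be the polynomial of degree $<N$ such that $R=Qf-P$ vanishes to order
$M$ at every point of $J$. Then $\cL(z^iQ)$ is the sum of the residues of
$z^iP/D$, which is the coefficient of $z^{-i-1}$ in the expansion of $P/D$ at
infinity. So our claim says that $\deg P<N-h$. Now consider
\begin{eqnarray*}
C(z)&=&Q(z)R(z+1)-\sigma Q(z+1)R(z)\\
&=&Q(z)Q(z+1)r(z)-Q(z)P(z+1)+\sigma Q(z+1)P(z).
\end{eqnarray*}
This rational function is non-zero by Lemma \ref{notrational}, applied to
$P/Q$. The first line shows that it vanishes to order $M$ at $n-1$ integers.
Since $m\le h\le N-h$, the second line shows that $C(z)\prod_{a\in S}(z+a/q)^e$ is a
polynomial of degree at most $m+N-h+eq$. Therefore $N-M\le m+N-h+eq$.
\qed

From now on $m$ is as in this Proposition, so that (\ref{sizem}) holds. We put
$$A_n=m!\,\Delta_m\in\bbbq^*.$$
Expanding the two Vandermonde determinants in $V^2$ gives Heine's formula
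\begin{equation}\label{heine}
A_n=\cL^{\otimes m}(V^2),
\end{equation}
where $\cL$ is applied to each of the variables $z_1,\ldots,z_m$.

\section{Estimates}
We bound $A_n$ at every place, beginning with $\infty$ and $p$.

\begin{proposition}\label{estimatesI}
We have
\begin{enumerate}
\item $\log|A_n|\le-m(N-m)\log n+n^2\bigl(3M^2/8-y^2\log4+o(1)\bigr)$,
\item $\log|A_n|_p\le-n^2\bigl((M^2/4-y^2)\log q+\delta\eta^2\log2+o(1)\bigr)$.
\end{enumerate}
\end{proposition}

{\bf Proof}. Write $\cL_j$ as a complex integral over the circle
$|z-j|=1/(2q)$. The rational function $F_j$ has no pole inside this circle and
is $O(n)$ on it. By (\ref{heine}), $|A_n|$ is therefore at most
$\exp(O(n\log n))$ times the maximum of $|V^2/\prod_aD(z_a)|$ on these circles.
The first assertion follows from Lemma \ref{energy}.

For the second assertion write $f=\sum f_iz^i$ and $1/D=\sum d_iz^{-i}$. The
$d_i$ are integers and vanish for $i<N$. Let $1<\rho<q$. Then
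$|f_i|_p\le C\rho^{-i}$, with $C$ independent of $n$. The residue theorem, applied
termwise, gives $\cL(z^a)=\sum_if_id_{a+i+1}$. Hence
$$|\cL(z^a)|_p\le C\rho^{a+1-N},\qquad |\Delta_m|_p\le C^m\rho^{m^2-mN}.$$
Letting $\rho\to q$ settles the case $\delta=0$.

When $\delta=1$ we put $w=z-1/q$ and write $f=\sum_{i\ge0}b_iw^{-i}$ and
$1/D=\sum_{i\ge0}d_i'w^i$. Let $q/2<\rho<q$. Then $|b_i|_2\le C\rho^i$ and
$|d_i'|_2\le q^{-N-i}$. For $a\le N-2$ the function $w^{a-i}/D$ has no residue at
infinity, so
$$\cL(w^a)=-\sum_{i>a}b_id'_{i-a-1},\qquad
|\cL(w^a)|_2\le C\rho^{a+1}q^{-N}.$$
We have $\Delta_m=\det(\cL(w^{a+b}))$ and $2m-2\le N-2$. Hence
$|\Delta_m|_2\le C^m\rho^{m^2}q^{-mN}$, and we let $\rho\to q/2$.
\qed

For the remaining primes we need some notation. Put
$$s(\theta)=\frac{(1-2\theta)^2}{4\theta(1-\theta)},\qquad
E(t)=\max\{\mu(e+M-\mu):\ \mu\in\bbbz,\ 0\le\mu\le et\}.$$
For $u\in(\bbbz/q\bbbz)^*$, let $b_1(u)<b_2(u)<\cdots$ be the integers $0<b<q/2$
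with $bu\bmod q\in S$. There are $|S|/2$ of them. Define
\begin{equation}\label{defW}
W=\frac1{\varphi(q)}\sum_u\ \sum_{t=1}^{|S|/2}
\bigl(E(t)-E(t-1)\bigr)\,s\bigl(b_t(u)/q\bigr).
\end{equation}
Finally put $E_2=\lfloor(M+e/2)^2\rfloor$. This is the largest value of
$\mu(e+2M-\mu)$ for $\mu\in\bbbz$.

\begin{proposition}\label{estimatesII}
Let $v_\ell$ be the $\ell$-adic valuation.
\begin{enumerate}
\item For every $\ell$ we have $-v_\ell(A_n)\le\sum_{\ell^i\le qn}\beta(\ell^i)$,
where $i\ge1$.
\item $\sum_{\ell>n/2}\log|A_n|_\ell\le n^2\bigl(E_2/8+W+o(1)\bigr)$.
\end{enumerate}
\end{proposition}

{\bf Proof}. Let $g\ge0$ be maximal with $\ell^g\le qn$. By (\ref{heine}), $A_n$
is a sum of terms $(\cL_{j_1}\otimes\cdots\otimes\cL_{j_m})(V^2)$. We evaluate
$\cL_j$ through the substitution $z=j+\ell^gt$.

Let $x$ be an element of $J$ other than $j$, or one of the points $\tau$ in
$F_j$. Then $q(j-x)$ is a non-zero integer of absolute value less than $qn$. So
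$0\le v_\ell(j-x)\le g$, and $z-x$ is $\ell^{v_\ell(j-x)}$ times a unit of
$\bbbz_\ell[[t]]$. It follows that the coefficients of $F_j\,dz/D$, as a Laurent
series in $t$, have valuation at least
$$-\sum_{i=1}^g\bigl(e-1+M\nu_{j\bmod\ell^i}\bigr).$$
For a class $c$ modulo $\ell^i$, let $m_c$ be the number of indices $a$ with
$j_a\in c$. After the substitution, $z_a-z_b$ is divisible by $\ell^i$ whenever
$i\le g$ and $j_a\equiv j_b\pmod{\ell^i}$. So the coefficients of $V^2$ have
valuation at least $\sum_{i=1}^g\sum_{c\bmod\ell^i}m_c(m_c-1)$. Our term
therefore has valuation at least
$$-\sum_{i=1}^g\ \sum_{c\bmod\ell^i}m_c(e+M\nu_c-m_c).$$
This proves the first assertion. In particular $A_n$ is $\ell$-integral for
$\ell>qn$.

Now let $n/2<\ell\le qn$, with $n$ so large that $g=1$. Exactly $(n-\ell)_+$
classes modulo $\ell$ contain two elements of $J$, and no class contains more.
Call $j\in J$ \emph{isolated} if it is alone in its class. For such $j$, let
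${\cal T}_j$ be the set of points $\tau$ in $F_j$ with $\tau\equiv j\pmod\ell$.
Define $\cL_j^0$ by
\begin{equation}\label{split}
\cL_j(P)=\cL_j^0(P)-\sum_{\tau\in{\cal T}_j}\Res_{z=\tau}\frac{Pr_\tau}{D}.
\end{equation}

We claim that $\cL^0_j$ maps $\bbbz_\ell[z]$ into $\bbbz_\ell$. Write
$D=(z-j)^MD_j$, so that $D_j(j)$ is an $\ell$-adic unit. The functions $1/D_j$,
$T(z-j)$ and $r_\tau$ for $\tau\notin{\cal T}_j$ lie in $\bbbz_\ell[[z-j]]$. Hence
the terms $T(z-j)$ and $r_\tau$ with $\tau\notin{\cal T}_j$ contribute
integrally. A point $\tau\in{\cal T}_j$ contributes the sum of the residues of
$Pr_\tau/D$ at $j$ and at $\tau$. In $\bbbz_\ell[z]$ the polynomial $D_j$ is
invertible modulo the monic polynomial $G=(z-j)^M(z-\tau)^e$. So this
contribution is the sum of the residues of $P_1/G$ for some
$P_1\in\bbbz_\ell[z]$, which is integral. This proves the claim.

We insert (\ref{split}) in (\ref{heine}) and expand. In each term, every
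variable receives a functional of one of three kinds.

\emph{(a) A functional $\cL_j$ with $j$ not isolated.} We substitute
$z=j+\ell t$ as before. If $\mu$ variables belong to one class, they lower the
valuation by at most $\mu(e+2M-\mu)\le E_2$.

\emph{(b) A residue at some $\tau\in{\cal T}_j$, with $j$ isolated.} We substitute
$z=\tau+\ell t$. Since $v_\ell(\tau-j)=1$, the coefficients of $r_\tau\,dz/D$ have
valuation at least $1-e-M$. If $\mu$ variables belong to ${\cal T}_j$, they
contribute $\ell^{\mu(\mu-1)}$ to $V^2$, and so they lower the valuation by at
most $\mu(e+M-\mu)$. The residue at $\tau$ kills the multiples of $(z-\tau)^e$.
An alternating polynomial in $e+1$ variables, of degree $<e$ in each, is zero.
So the term vanishes if more than $e$ variables receive the same $\tau$. We may
thus assume that $\mu\le e|{\cal T}_j|$, and the loss is at most
$E(|{\cal T}_j|)$.

\emph{(c) A functional $\cL_j^0$.} By our claim it does not lower the valuation.

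Altogether,
\begin{equation}\label{largeprime}
-v_\ell(A_n)\le E_2(n-\ell)_++\sum_{j\ {\rm isolated}}E(|{\cal T}_j|).
\end{equation}
An integer $j$ is an isolated element of $J$ precisely when
$|j|<\min(n/2,\ell-n/2)$, and then $|j|<\ell/2$. The elements of ${\cal T}_j$ are the
numbers $j-{\rm sgn}(j)\,b\ell/q$, where $b$ is an integer with
$0<b<q|j|/\ell$ and $b\ell\bmod q\in S$. Hence $|{\cal T}_j|\le|S|/2$, and
$|{\cal T}_j|\ge t$ if and only if $|j|>\theta\ell$, where $\theta=b_t(\ell)/q$.
The number of isolated $j$ with this property is $n\phi_\theta(\ell/n)+O(1)$, with
$$\phi_\theta(x)=2\bigl(\min(1/2,x-1/2)-\theta x\bigr)_+ .$$
The graph of $\phi_\theta$ is a triangle of height $1-2\theta$ over the interval
from $1/(2-2\theta)$ to $1/(2\theta)$. Its area is $s(\theta)$. We also have
$\int_{1/2}^1(1-x)\,dx=1/8$. The second assertion now follows from
(\ref{largeprime}) and (\ref{pnt}).
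\qed

These estimates combine into the following criterion.

\begin{theorem}\label{criterion}
Let $f$ have type $(S,e)$ and let $M\ge2$. Suppose that for some $0\le y<1/2$,
$$\frac{e\eta}2+\frac{M^2}{16}+\frac{E_2}8+W+y^2(\gamma-\log2)-\kappa
<\Bigl(\frac{M^2}4-y^2\Bigr)L+\delta\eta^2\log2.\eqno{{\rm(C)}}$$
Then at least one of $f(0),f'(0),\ldots,f^{(M-1)}(0)$ is irrational.
\end{theorem}

{\bf Proof}. Otherwise (\ref{hypothesis}) holds, and we obtain the non-zero
rational numbers $A_n$. Add the bounds of Propositions \ref{estimatesI} and
\ref{estimatesII}, using Lemma \ref{smallprimes} for the primes $\ell\le n/2$.
The terms $m(N-m)\log n$ cancel. We find that the left hand side of
(\ref{product}) is at most $(c+o(1))n^2$, where $c$ is the left hand side of (C)
minus the right hand side. As $c<0$, this is impossible for large $n$.
\qed

\section{Application I}
Our first application mixes the weights $2$ and $3$.

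\begin{theorem}\label{mainI}
The numbers $1,\zeta_2(2),\zeta_2(3)$ are linearly independent over $\bbbq$.
So are the numbers $1,L_2(2,\chi_8),L_2(3,\chi_8)$.
\end{theorem}

{\bf Proof}. Let $p=2$ and $q=4$. For $\chi=1$ put
$$\sigma=1,\qquad Y_k(z)=Z_k(z+1/4),$$
and for $\chi=\chi_8$ put
$$\sigma=-1,\qquad Y_k(z)=2^{-k}\bigl(Z_k(z/2+1/8)-Z_k(z/2+5/8)\bigr).$$
By (\ref{values2}) in the Appendix, $L_2(k,\chi)=2\cdot4^{-k}Y_k(0)$ for $k\ge2$
in both cases. Lemma \ref{identities} gives
$$Y_k'=-kY_{k+1},\qquad Y_k(z)-\sigma Y_k(z+1)=(z+1/4)^{-k}.$$
Hence the odd functions $g_k(z)=Y_k(z)-Y_k(-z)$ satisfy
$$g_k(z+1)=\sigma g_k(z)-\frac{\sigma}{(z+1/4)^k}-\frac{(-1)^k}{(z+3/4)^k}.$$

Suppose the Theorem is false. Then $c_1Y_2(0)+2c_2Y_3(0)\in\bbbq$ for some
rational $c_1,c_2$, not both zero. Put $f=c_1g_1+c_2g_2$. Then
$$f(0)=0,\qquad f'(0)=-2c_1Y_2(0)-4c_2Y_3(0)\in\bbbq,\qquad f''(0)=0.$$
By Lemma \ref{identities}(3), $f$ is a linear combination of the functions in
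Lemma \ref{analytic}, and the terms $\Log w$ cancel. So $f$ has type
$(\{1,3\},2)$, and we may take $\delta=1$.

We apply Theorem \ref{criterion} with $e=2$, $M=3$ and $y=0$. We have $E_2=16$,
$E(1)=6$ and $s(1/4)=1/3$, so $W=2$. Since $L=3\log2$, condition (C) reads
$$\frac32+\frac9{16}+2+2<9\log2.$$
The left hand side is $6.0625$ and the right hand side exceeds $6.23$. This is
a contradiction.
\qed

\begin{corollary}
The numbers $\zeta_2(3)/\zeta_2(2)$ and $L_2(3,\chi_8)$ are irrational.
\end{corollary}

\section{Application II}
We turn to Hurwitz values of one weight. Here $f$ can be built from the
digamma function alone, so that $e=1$.

\begin{proposition}\label{oneweight}
Let $k\in\{2,3\}$, and let ${\cal A}$ be a set of integers $0<a<q/2$ prime to $p$.
Put $e=1$, $M=k+1$ and $S={\cal A}\cup(q-{\cal A})$. Put $\delta=1$ if $p=k=2$
and $\delta=0$ otherwise. If {\rm(C)} holds for some $y$, then $1$ and the numbers
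$Z_k(a/q)$, $a\in{\cal A}$, are linearly independent over $\bbbq$.
\end{proposition}

{\bf Proof}. Suppose that $\xi=\sum_{a\in{\cal A}}c_aZ_k(a/q)$ is rational, where
the $c_a$ are rational and not all zero. Let $\epsilon=(-1)^{k-1}$ and
$$g(z)=\sum_{a\in{\cal A}}c_a\bigl(Z_1(a/q+z)+\epsilon Z_1(a/q-z)\bigr),
\qquad f=g-g(0).$$
As $Z_1(a/q-z)=Z_1(z+1-a/q)$, we have
$$f(z+1)=f(z)-\sum_{a\in{\cal A}}c_a
\Bigl(\frac1{z+a/q}+\frac{\epsilon}{z+1-a/q}\Bigr).$$
By Lemma \ref{analytic}, $f$ has type $(S,1)$. When $p=k=2$ the terms $\Log w$
cancel, so $\delta=1$ is allowed.

Lemma \ref{identities}(1) gives $Z_1(x+z)=\sum_{i\ge0}Z_{i+1}(x)(-z)^i$. Hence
$f=-2\xi z+O(z^3)$ when $k=2$, and $f=2\xi z^2+O(z^4)$ when $k=3$. In both cases
the first $M$ Taylor coefficients are rational. This contradicts Theorem
\ref{criterion}.
\qed

For $k=2$ we have $E_2=12$, and the differences $E(t)-E(t-1)$ are
$3,1,0,0,\ldots$ For $k=3$ we have $E_2=20$, and the differences are
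$4,2,0,0,\ldots$

\begin{theorem}\label{mainII}
Let $q$ be any power of a prime $p$. Let $a,b$ be integers prime to $p$ with
$a\not\equiv\pm b\pmod q$. Then $1,Z_3(a/q),Z_3(b/q)$ are linearly independent
over $\bbbq$.
\end{theorem}

{\bf Proof}. The hypothesis forces $q\ge5$. By Lemma \ref{identities} we may
assume that $0<a<b<q/2$. We use Proposition \ref{oneweight} with $k=3$,
${\cal A}=\{a,b\}$ and $y=0$. Condition (C) becomes $9/2+W<4L$.

Note that $s(\theta)=s(1-\theta)=\frac1{4\theta}+\frac1{4(1-\theta)}-1\ge0$. The
two numbers $s(b_t(u)/q)$ are, in some order, $s(\{a\bar u/q\})$ and
$s(\{b\bar u/q\})$, where $\bar u$ is an inverse of $u$ modulo $q$. Bounding both
weights in (\ref{defW}) by $4$, we get
$$W\le\frac8{\varphi(q)}\sum_{0<c<q,\ p\nmid c}s(c/q)
=\frac{4p}{p-1}\Bigl(H_q-\frac1pH_{q/p}\Bigr)-8,$$
where $H_t=1+1/2+\cdots+1/t$. The Euler--Maclaurin inequalities
$$-\frac1{12t^2}<H_t-\log t-\gamma-\frac1{2t}<0$$
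give
$$\frac p{p-1}\Bigl(H_q-\frac1pH_{q/p}\Bigr)
<L+\gamma+\frac{p^2}{12(p-1)q^2}\le L+\gamma+\frac1{12}.$$
Hence $9/2+W<4L+4\gamma-19/6$. This is less than $4L$, because $4\gamma<2.31$.
\qed

\section{Application III}
For small moduli we can include all Hurwitz values at once.

\begin{theorem}\label{mainIII}
Let $(k,q)$ be one of $(2,5),(2,8),(3,5),(3,7),(3,8)$. Then $1$ and the numbers
$Z_k(a/q)$, with $0<a<q/2$ and $p\nmid a$, are linearly independent over $\bbbq$.
\end{theorem}

{\bf Proof}. The cases $(3,5)$ and $(3,8)$ are contained in Theorem \ref{mainII}.
For the others we use Proposition \ref{oneweight}, with $S$ the set of all
residues prime to $p$. The numbers $b_t(u)$ are then independent of $u$. We need
the values
$$s(\tfrac15)=\tfrac9{16},\quad s(\tfrac25)=\tfrac1{24},\quad
s(\tfrac17)=\tfrac{25}{24},\quad s(\tfrac27)=\tfrac9{40},\quad
s(\tfrac18)=\tfrac97,\quad s(\tfrac38)=\tfrac1{15}.$$

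For $(k,q)=(2,8)$ we take $y=0$. We have $W=27/7+1/15=412/105$, $L=4\log2$ and
$\delta=1$. Condition (C) reads
$$\frac34+\frac9{16}+\frac32+\frac{412}{105}<\frac{45}4\log2.$$
The left hand side is less than $6.74$ and the right hand side exceeds $7.79$.

For $(k,q)=(2,5)$ we take $y=1/8$. We have $W=27/16+1/24=83/48$ and $\kappa=0$.
Condition (C) reads
$$\frac{11}{16}+\frac9{16}+\frac32+\frac{83}{48}+\frac{\gamma-\log2}{64}
<\frac{143}{64}\cdot\frac54\log5.$$
The left hand side is less than $4.478$ and the right hand side exceeds $4.495$.

For $(k,q)=(3,7)$ we take $y=1/8$. We have $W=25/6+9/20=277/60$ and
$\kappa=(3-\log4)/64$. Condition (C) reads
$$\frac{15}{16}+1+\frac52+\frac{277}{60}+\frac{\gamma+\log2-3}{64}
<\frac{255}{64}\cdot\frac76\log7.$$
The left hand side is less than $9.028$ and the right hand side exceeds $9.045$.
\qed

\begin{corollary}
Each of the following triples is linearly independent over $\bbbq$:
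$$1,\ \zeta_2(2),\ L_2(2,\chi_8);\qquad 1,\ \zeta_2(3),\ L_2(3,\chi_8);\qquad
1,\ L_5(3,1),\ L_5(3,\chi_5).$$
\end{corollary}

{\bf Proof}. By (\ref{values2}), (\ref{values5}) and Lemma \ref{identities}(3),
these triples span the same spaces as the numbers in Theorem \ref{mainIII} for
$(k,q)=(2,8),(3,8),(3,5)$.
\qed

Condition (C) fails for $(k,q)=(2,7)$ and $(3,9)$, and also for the $3$-adic
analogue of Theorem \ref{mainI}. We have not been able to settle these cases.

\section{Appendix: $p$-adic $L$-values}
Let $\omega$ be the Teichm\"uller character, of conductor $p$ for odd $p$ and
conductor $4$ for $p=2$. Put $\langle a\rangle=a/\omega(a)$. Let $F$ be a common
multiple of the conductors of $\chi$ and $\omega$. According to
\cite[Theorem 5.11]{Was97},
$$L_p(s,\chi)=\frac1{F(s-1)}\sum_{0<a<F,\ p\nmid a}\chi(a)\langle a\rangle^{1-s}
\sum_{i\ge0}\binom{1-s}{i}B_i\Bigl(\frac Fa\Bigr)^i.$$
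For an integer $k\ge2$ this becomes
$$L_p(k,\chi)=F^{-k}\sum_{0<a<F,\ p\nmid a}\chi(a)\,\omega(a)^{k-1}Z_k(a/F).$$
When $\chi$ is even, the terms with $a$ and $F-a$ are equal by Lemma
\ref{identities}(3). For $p=2$ and $F=4,8$ we obtain
\begin{equation}\label{values2}
\begin{aligned}
\zeta_2(k)&=2\cdot4^{-k}Z_k(1/4)=2\cdot8^{-k}\bigl(Z_k(1/8)+Z_k(5/8)\bigr),\\
L_2(k,\chi_8)&=2\cdot8^{-k}\bigl(Z_k(1/8)-Z_k(5/8)\bigr).
\end{aligned}
\end{equation}
For $p=5$ we have $\omega^2=\chi_5$, so that
\begin{equation}\label{values5}
\begin{aligned}
L_5(3,1)&=2\cdot5^{-3}\bigl(Z_3(1/5)-Z_3(2/5)\bigr),\\
L_5(3,\chi_5)&=2\cdot5^{-3}\bigl(Z_3(1/5)+Z_3(2/5)\bigr).
\end{aligned}
\end{equation}
Some authors write $\zeta_p(k)$ for $L_p(k,\omega^{1-k})$. For $p=2$ and odd $k$
this agrees with our notation. For even $k$ their value is zero, and ours is the
$2$-adic counterpart of $\sum_{i\ge0}(-1)^i(2i+1)^{-k}$.

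\end{document}
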